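\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb R}\def\TT{\mathbb T}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\ep{\epsilon}\def\de{\delta}\def\si{\sigma}\def\ze{\zeta}
\def\la{\langle}\def\ra{\rangle}

\title{\large\bf The strong uniqueness and the coalescence for passive particles\\ in the stochastic Burgers flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A passive particle on a Kardar-Parisi-Zhang or Edwards-Wilkinson interface $h$ obeys the equation $\dot x=\lambda\partial_xh(t,x)$, whose right side is as rough as white noise. We first derive an SPDE for the distribution function of $e^{-2\lambda h}$. We then use it to prove that, on the circle and for every $\lambda\ne0$, the equation has a pathwise unique strong solution, which is the limit of the solutions with mollified velocity. We also show that the trajectories coalesce into finitely many points at every positive time, and that their local limit is a fractional Brownian motion of index $3/4$.
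\end{abstract}

\section{Introduction}

The Kardar-Parisi-Zhang (KPZ) equation
\begin{equation}\label{kpz}
\partial_th=\tfrac12\partial_x^2h+\tfrac\beta2(\partial_xh)^2+\dot W
\end{equation}
is the basic model for a randomly growing interface; see \cite{KPZ} and Hairer \cite{Ha}. For $\beta=0$ it is the Edwards-Wilkinson equation. The slope $\partial_xh$ solves the stochastic Burgers equation. A particle that slides on the interface, or equivalently is carried by the Burgers velocity field, obeys
\begin{equation}\label{slider}
\dot x_t=\lambda\,\partial_xh(t,x_t).
\end{equation}
At each positive time $\partial_xh$ is only a distribution, so (\ref{slider}) has no classical meaning.

Such passive particles have been studied in physics for more than thirty years, mostly through lattice models and scaling arguments. Bohr and Pikovsky \cite{BP} and Drossel and Kardar \cite{DK} investigated their anomalous diffusion. Chin \cite{Ch} and Nagar et al \cite{NBM} observed that they merge and form strong clusters. The continuum problem is to decide whether (\ref{slider}) determines a trajectory at all, whether that trajectory is a function of the interface, and whether different trajectories merge.

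Rigorous results are available when the equation is made more regular. If an independent Brownian motion is added to (\ref{slider}), one can use the theory of Delarue and Diel \cite{DD}; see also Cannizzaro and Chouk \cite{CC}. It rests on a parabolic equation and needs a positive diffusivity. Huveneers and Simenhaus \cite{HS} treated (\ref{slider}) for a Brownian interface that relaxes by the deterministic heat equation, and is thus smooth at positive times. They found the short time exponent $3/4$. For one-dimensional velocities that are white in time, spatial regularity $1/2$ is the borderline for strong solutions; see Le Jan and Raimond \cite{LR} and Warren and Watanabe \cite{WW}. The scaling arguments of Chaves et al \cite{CG} suggest that (\ref{slider}) lies exactly on this borderline. For other rough Ornstein-Uhlenbeck velocities, non-uniqueness of trajectories is proved in the recent preprint \cite{OU}. To our knowledge, neither existence nor uniqueness was known for (\ref{slider}) itself.

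Our approach comes from population models. Li et al \cite{LLXZ} described the generalized Fleming-Viot process by an SPDE for its distribution function, following Bertoin and Le Gall \cite{BL}, Dawson and Li \cite{DL} and Xiong \cite{X}. In that equation the noises at two levels differ by a martingale whose variance is at most proportional to the distance between the levels. They read the equation along a path, which removes the Laplacian, and obtained uniqueness by the argument of Yamada and Watanabe \cite{YW}.

In this paper we apply this idea to the density $e^{-2\lambda h}$. Along a solution of (\ref{slider}) the Laplacian in the equation for the distribution function cancels the singular velocity. What remains is a noise of Yamada-Watanabe type and a defect, which we show to be more regular than scaling alone predicts. On the circle, for all $\beta$ and all $\lambda\ne0$, we prove that the trajectories of the mollified equation converge in probability, with no renormalization and with a limit independent of the mollifier. The limit is the unique strong solution of the transformed equation. We then prove the coalescence and identify the local limit of a trajectory. The results hold for a general class of nonlinear stochastic heat equations.

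Several further ideas are borrowed. The change of variable is of the type introduced by Zvonkin \cite{Z}. The defect is integrated by the nonlinear Young integral of Catellier and Gubinelli \cite{CGu}, and is estimated by a martingale decomposition in the spirit of Gordin \cite{Go} and L\^e \cite{Le}. The local linearization in Section 5 follows Foondun et al \cite{FKM}. The choice of coordinate was suggested by the non-crossing ancestral lines of super-Brownian motion, for which Burdzy and Le Gall \cite{BuL} proved H\"older bounds of every order below $3/4$.

Section 2 introduces the velocity field. In Section 3 we derive the SPDE for the distribution function and estimate its defect. Section 4 contains the existence and uniqueness of trajectories, and Section 5 their coalescence and local behavior. One computation is deferred to the Appendix.

\section{The velocity field}

Let $\TT=\RR/\mathbb Z$. We regard functions on $\TT$ as periodic functions on $\RR$, and write $\la\cdot,\cdot\ra$ for the inner product of $L^2(\TT)$. Let $W$ be an $(\cF_t)$-white noise on $\RR_+\times\TT$, where $(\cF_t)$ satisfies the usual conditions. Write $\EE_s=\EE[\,\cdot\,|\cF_s]$, and $\|\cdot\|_q$ for the norm of $L^q(\PP)$, $2\le q<\infty$. Let $p_t$ and $P_t$ be the heat kernel and semigroup of $\frac12\partial_x^2$ on $\TT$.

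Let $O$ be an open interval, and let $g,\ell\in C^\infty(O)$ be such that $g\ell'$ never vanishes. Let $\ze$ be a continuous adapted $O$-valued solution of
\begin{equation}\label{she}
\ze_t(x)=P_t\ze_0(x)+\int_0^t\!\!\int_\TT p_{t-s}(x-y)g(\ze_s(y))W(ds\,dy).
\end{equation}
The following assumption is in force throughout.

\medskip\noindent{\bf Assumption (I)}: For every $q$ we have $\|\ze_0(0)\|_q<\infty$ and $\|\ze_0(x)-\ze_0(y)\|_q\le C_q|x-y|^{1/2}$.

\medskip
Put
\[V=\ell(\ze),\qquad \si=g(\ze)\ell'(\ze),\qquad M(ds\,dy)=\si_s(y)W(ds\,dy).\]
We study the equation
\begin{equation}\label{ode}
\dot x_t=-\tfrac12\partial_xV_t(x_t).
\end{equation}
For $\beta\ne0$, the Cole-Hopf solution of (\ref{kpz}) is $h=\beta^{-1}\log\ze$ with $g(z)=\beta z$. Here $\ze$ stays strictly positive if $\ze_0$ is; see \cite{Mu,Ha}. We then take $O=(0,\infty)$ and $\ell(z)=-2\lambda\beta^{-1}\log z$. For $\beta=0$ we take $O=\RR$, $g=1$ and $\ell(z)=-2\lambda z$. In both cases (\ref{ode}) is (\ref{slider}) and $\si=-2\lambda$. Assumption (I) holds if $h(0,\cdot)$ is a Brownian bridge or a deterministic function in $C^{1/2}(\TT)$.

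Let $\kappa$ be a smooth probability density with compact support. For $0<\ep\le1$ put $\kappa_\ep(x)=\ep^{-1}\kappa(x/\ep)$, $\check\kappa_\ep(x)=\kappa_\ep(-x)$ and $V^\ep_t=\kappa_\ep*V_t$. Let $X^\ep(y)$ be the real-valued solution of
\begin{equation}\label{odee}
\dot x_t=-\tfrac12\partial_xV^\ep_t(x_t),\qquad x_0=y.
\end{equation}

We now make a reduction. Let compact intervals $O_n$ increase to $O$, and let $S_n$ be the first time that $\ze$ takes a value outside $O_n$. Then $S_n\uparrow\infty$ a.s. Changing $g$ and $\ell$ outside $O_n$ does not change $\ze$, or any process constructed below, before $S_n$. So in all proofs we fix an integer $T$ and assume that $g,\ell\in C_c^\infty(\RR)$. We also assume that $|\si|$ is bounded below by a positive constant before a stopping time $S$. The theorems need only be proved on $\{S>T\}$. The moment bounds below refer to this reduced setting, and their constants may depend on $q$ and $T$ but not on $\ep$.

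The Burkholder-Davis-Gundy (BDG) inequality gives the standard estimate (see Walsh \cite{Wa})
\begin{equation}\label{hol}
\|\ze_t(x)-\ze_s(y)\|_q\le C\big(|t-s|^{1/4}+|x-y|^{1/2}\big),\qquad s,t\le T.
\end{equation}
The same bound holds for $V$, $V^\ep$, $e^V$ and $e^{V^\ep}$.

For a continuous field $F_t(x)$ on $[0,T]\times\RR$ write $F_{s,t}=F_t-F_s$. A dyadic interval of level $n\ge0$ is an interval $[k2^{-n},(k+1)2^{-n}]\subset[0,T]$. Fix $\theta=1/50$ and put
\[\|F\|_*=\sup\Big\{\frac{|F_{s,t}(y)-F_{s,t}(x)|}{(t-s)^{1+\theta}}:\ [s,t]\text{ dyadic},\ |y-x|\le(t-s)^{2/3}\Big\}.\]
Let $[x]_\alpha$ be the $\alpha$-H\"older seminorm of a path on $[0,T]$, and put $[x]=[x]_{2/3}$.

\begin{lemma}\label{young}
Suppose that $F_t(0)=0$ for all $t$, that $\|F\|_*<\infty$ and that $[x]<\infty$. The left-point Riemann sums over dyadic partitions then define a continuous function $t\mapsto\int_0^tF(dv,x_v)$. If also $[x']<\infty$ and $R_t=\int_0^tF(dv,x_v)-\int_0^tF(dv,x'_v)$, then for all $s<t$ and $\de=t-s$,
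\begin{equation}\label{Rb}
|R_t-R_s|\le C\|F\|_*(1+[x]+[x'])\big(\de^{1+\theta}+|x_s-x'_s|\de^{1/3+\theta}\big).
\end{equation}
Here the seminorms may be taken over $[s,t]$ only.
\end{lemma}

\begin{proof}
Let $[s,t]$ be dyadic. Passing from level $k-1$ to level $k$ changes the Riemann sum over $[s,t]$ by at most $2^k\de$ terms $F_{b,c}(x_b)-F_{b,c}(x_a)$, where $b-a=c-b=2^{-k}$. Each is at most $\|F\|_*(1+[x])2^{-k(1+\theta)}$ in absolute value. Thus the sums converge and
\begin{equation}\label{sew}
\Big|\int_s^tF(dv,x_v)-F_{s,t}(x_s)\Big|\le C\|F\|_*(1+[x])\de^{1+\theta}.
\end{equation}
Moreover $|F_{s,t}(x_s)-F_{s,t}(x_s')|\le\|F\|_*(\de^{1+\theta}+|x_s-x'_s|\de^{1/3+\theta})$. This proves (\ref{Rb}) for dyadic intervals. Any interval with dyadic endpoints is a union of dyadic intervals, with a bounded number of each level, and summing gives (\ref{Rb}) for it. Taking $x'=0$ shows that the integral extends continuously to all $t$.
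\end{proof}

\section{An SPDE for the distribution function}

In this section we study the density $\rho^\ep=\exp V^\ep$, which is bounded above and below by positive constants. Its distribution function and its flux are
\[U^\ep_t(x)=\int_0^x\rho^\ep_t(y)dy,\qquad J^\ep_t(x)=\frac12\int_0^t\partial_x\rho^\ep_v(x)dv=\frac12\int_0^t\partial_x^2U^\ep_v(x)dv.\]
Let $\chi_x\in L^2(\TT)$ be defined by $\la f,\chi_x\ra=\int_0^xf(y)dy$ for periodic $f$. For a continuous adapted process $x$ put
\[\int_0^tN^\ep(dv,x_v)=\int_0^t\!\!\int_\TT\big(\check\kappa_\ep*(\chi_{x_v}\rho^\ep_v)\big)(y)M(dv\,dy).\]
We write $N^\ep_t(x)$ when the path is constant. By BDG,
\begin{equation}\label{Nb}
\|N^\ep_{s,t}(y)-N^\ep_{s,t}(x)\|_q\le C(t-s)^{1/2}|y-x|^{1/2},\qquad|y-x|\le1,
\end{equation}
so $N^\ep$ has a continuous version. We define the {\it defect} $K^\ep$ by the SPDE
\begin{equation}\label{spde}
U^\ep_t(x)=U^\ep_0(x)+J^\ep_t(x)-J^\ep_t(0)+N^\ep_t(x)+K^\ep_t(x).
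\end{equation}
The symbols $\rho,U,N$ without superscript refer to the same objects with no mollification.

To estimate the defect, fix $\ep>0$ and put, for $f\in L^2(\TT)$,
\[\cK_{s,t}(f)=\Big\la\rho^\ep_t-\rho^\ep_s-\frac12\int_s^t\partial_x^2\rho^\ep_vdv,\,f\Big\ra-\int_s^t\!\!\int_\TT\check\kappa_\ep*(f\rho^\ep_v)\,dM.\]
This is additive in time and continuous from $L^2(\TT)$ to $L^q(\PP)$, and
\[K^\ep_{s,t}(y)-K^\ep_{s,t}(x)=\cK_{s,t}(\chi_y-\chi_x).\]
For $0<r\le1$, call $f\in C^2(\TT)$ an {\it $r$-bump} if it is supported in an arc of length at most $r$ and $|f^{(j)}|\le r^{-j}$ for $j=0,1,2$.

\begin{lemma}\label{box}
If $f$ is an $r$-bump, then $\|\cK_{s,t}(f)\|_q\le C\max(t-s,r^2)$.
\end{lemma}

\begin{proof}
By additivity we may assume $t-s\le r^2$. Fix $x_0$ in the support of $f$, and put $\rho_*=\rho^\ep_s(x_0)$. On $[s,t]\times\mathrm{supp}f$, Taylor's formula and (\ref{hol}) give
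\[\rho^\ep_v(x)=\rho_*+\rho_*\big(V^\ep_v(x)-V^\ep_s(x_0)\big)+\mathcal E_v(x),\qquad\|\mathcal E_v(x)\|_q\le Cr.\]
Move the two derivatives in $\cK_{s,t}(f)$ onto $f$. Constants contribute nothing to the first term, and $\mathcal E$ contributes at most $Cr(r+r^2\cdot r^{-1})\le Cr^2$ in $L^q$. Convolution with $\check\kappa_\ep$ is a contraction of $L^2(\TT)$. Hence replacing $\rho^\ep_v$ by $\rho_*$ in the stochastic integral costs at most
\[C\Big(\int_s^t\!\!\int f(x)^2\|\rho^\ep_v(x)-\rho_*\|_q^2\,dx\,dv\Big)^{1/2}\le Cr^2.\]
So $\|\cK_{s,t}(f)-\rho_*\cL(\check\kappa_\ep*f)\|_q\le Cr^2$, where
\[\cL(f)=\la V_t-V_s,f\ra-\frac12\int_s^t\la V_v,f''\ra dv-\int_s^t\!\!\int_\TT f\,dM.\]
Since $\check\kappa_\ep*f$ is an average of translates of $f$, it remains to show that $\|\cL(f)\|_q\le Cr^2$ for every $r$-bump. Apply the same linearization to $V=\ell(\ze)$. Up to an error $Cr^2$ in $L^q$, it turns $\cL(f)$ into
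\[\ell'(\ze_s(x_0))\Big[\la\ze_t-\ze_s,f\ra-\frac12\int_s^t\la\ze_v,f''\ra dv-\int_s^t\!\!\int_\TT fg(\ze)\,dW\Big].\]
This vanishes by the weak form of (\ref{she}).
\end{proof}

Lemma \ref{box} alone just fails to bound $\|K^\ep\|_*$. The gain comes from cancellation in time, for which we need the next lemma. It is a consequence of Galilean invariance and is proved in the Appendix.

\begin{lemma}\label{shear}
For $s<t\le T$ and $j=1,2,3$ we have $\|\partial_x^j\EE_s\rho^\ep_t(x)\|_q\le C(t-s)^{1/4-j/2}$.
\end{lemma}

\begin{lemma}\label{mean}
For $t-s\le1$ we have $\|\EE_s\cK_{s,t}(f)\|_q\le C(t-s)^{3/8}\int_\TT|f|$.
\end{lemma}

\begin{proof}
Let $2\eta\le t-s$ and $F_v=\EE_s\rho^\ep_v$. Then $\EE_s\cK_{s+\eta,s+2\eta}(f)=\la k,f\ra$, where
\[k=F_{s+2\eta}-F_{s+\eta}-\frac12\int_{s+\eta}^{s+2\eta}\partial_x^2F_v\,dv.\]
By Lemma \ref{shear}, $\|k'(x)\|_q\le C\eta^{-1/4}$. Put $r=\eta^{5/8}$, so that $r^2\le\eta$. Let $f_r\ge0$ be an $r$-bump centered at $x$, with integral comparable to $r$. Lemma \ref{box} gives $\|\la k,f_r\ra\|_q\le C\eta$. Therefore
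\[\|k(x)\|_q\le C\eta/r+Cr\eta^{-1/4}\le C\eta^{3/8}.\]
Now sum over $\eta=2^{-i}(t-s)$, $i\ge1$. This is allowed because $\cK_{s,s+\eta}(f)\to0$ in $L^q$ as $\eta\to0$, for fixed $\ep$.
\end{proof}

\begin{proposition}\label{defect}
For $\de=t-s\le1$ and $|y-x|\le\sqrt\de$,
\begin{gather}
\|K^\ep_{s,t}(y)-K^\ep_{s,t}(x)\|_q\le C|y-x|^{1/2}\de^{11/16},\label{Kb}\\
\|J^\ep_{s,t}(y)-J^\ep_{s,t}(x)\|_q\le C|y-x|^{1/2}\de^{1/2},\qquad\|J^\ep_{s,t}(x)\|_q\le C\de^{3/4}.\label{Jb}
\end{gather}
As $\ep\to0$, the fields $U^\ep,N^\ep,J^\ep,K^\ep$ converge, locally uniformly and in every $L^q$, to continuous adapted fields $U,N,J,K$. The limits do not depend on $\kappa$ and satisfy (\ref{spde}), (\ref{Kb}) and (\ref{Jb}). Further, $\|K^\ep\|_*$ is bounded in every $L^q$, and $\|K^\ep-K\|_*\to0$ in every $L^q$.
\end{proposition}

\begin{proof}
We first show that every $r$-bump with $r\le\sqrt\de$ satisfies
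\begin{equation}\label{bump}
\|\cK_{s,t}(f)\|_q\le Cr^{1/2}\de^{11/16}.
\end{equation}
For $r\ge\de^{5/8}$ this follows from Lemma \ref{box}. Otherwise put $\eta=r\de^{3/8}\in[r^2,\de]$. Divide $[s,t]$ by points $t_i$ into $n=\lfloor\de/\eta\rfloor$ equal parts, and consider the martingale
\[m_i=\EE_{t_i}\cK_{s,t}(f)=\cK_{s,t_i}(f)+\EE_{t_i}\cK_{t_i,t}(f).\]
By Lemmas \ref{box} and \ref{mean}, $m_0$ and all increments of $m$ have $L^q$ norm at most $C\eta$. Burkholder's inequality gives $\|m_n\|_q\le C\sqrt n\,\eta\le C\sqrt{\de\eta}$, which is (\ref{bump}).

The indicator of an interval of length $r$ is an $L^2$-convergent sum $\sum_{j\ge0}f_j$, where $f_j$ is a sum of a bounded number of bounded multiples of $2^{-j}r$-bumps. To see this, take differences of its mollifications at the scales $2^{-j}r$. Thus (\ref{bump}) implies (\ref{Kb}).

The first bound in (\ref{Jb}) follows from (\ref{spde}), (\ref{Nb}) and (\ref{Kb}), since the terms involving $U^\ep$ contribute at most $C|y-x|\de^{1/4}$. Let $\psi$ be a mollifier at scale $\sqrt\de$. Then $\psi*J^\ep_{s,t}=\frac12\int_s^t\psi'*\rho^\ep_v\,dv$, whose $L^q$ norm at each point is at most $C\de^{3/4}$ by (\ref{hol}). Together with the first bound this gives the second.

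The fields $U^\ep$ and $N^\ep$ converge pointwise in $L^q$ to $U$ and $N$. For each mollifier $\psi$, the field $\psi*J^\ep_t$ converges to $\frac12\int_0^t\psi'*\rho_v\,dv$. By (\ref{Jb}), $J^\ep$ itself converges pointwise in $L^q$, and its limit does not depend on $\kappa$. So the same is true of $K^\ep$. All these fields are H\"older continuous in $L^q$ uniformly in $\ep$, so Kolmogorov's criterion makes the convergence locally uniform.

Finally let $\de=2^{-n}$. By (\ref{Kb}) and Kolmogorov's criterion, the oscillation of $K^\ep_{s,t}$ on an interval of length $2\de^{2/3}$ has $L^q$ norm at most $C\de^{1/3+11/16}=C\de^{49/48}$. By periodicity of the spatial increments, $C\de^{-5/3}$ such rectangles cover level $n$. So the contribution of level $n$ to $\|K^\ep\|_*$ has $L^q$ norm at most $C\de^{1/48-1/50-5/(3q)}$, which is summable in $n$ for large $q$. The contribution of each fixed level to $\|K^\ep-K\|_*$ tends to zero. The last two assertions follow.
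\end{proof}

\section{Existence and uniqueness of the trajectories}

In this section we read (\ref{spde}) along a trajectory. Let $x$ be an adapted solution of the differential equation in (\ref{odee}). For a dyadic interval $[s,t]$,
\[U^\ep_t(x_t)-U^\ep_s(x_s)=\big[U^\ep_t(x_t)-U^\ep_t(x_s)\big]+J^\ep_{s,t}(x_s)-J^\ep_{s,t}(0)+N^\ep_{s,t}(x_s)+K^\ep_{s,t}(x_s).\]
Sum over a dyadic partition and let the mesh tend to zero. The first two terms on the right give $\int(\rho^\ep_v(x_v)\dot x_v+\frac12\partial_x\rho^\ep_v(x_v))dv$, which vanishes because $\partial_x\rho^\ep=\rho^\ep\partial_xV^\ep$. Hence
\begin{equation}\label{labe}
U^\ep_t(x_t)=U^\ep_0(x_0)-J^\ep_t(0)+\int_0^tN^\ep(dv,x_v)+\int_0^tK^\ep(dv,x_v).
\end{equation}
Every term here has a meaning at $\ep=0$. We say that a continuous adapted process $x$ is a {\it solution} of (\ref{ode}) if its paths are locally $2/3$-H\"older continuous and
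\begin{equation}\label{lab}
U_t(x_t)=U_0(x_0)-J_t(0)+\int_0^tN(dv,x_v)+\int_0^tK(dv,x_v),\qquad t\ge0.
\end{equation}
The first integral is an It\^o integral and the second is that of Lemma \ref{young}.

\begin{lemma}\label{apriori}
For $\alpha<3/4$, the variable $H_\ep=\sup_y[X^\ep(y)]_\alpha$ is bounded in every $L^q$, uniformly in $\ep$.
\end{lemma}

\begin{proof}
We may assume $\alpha>2/3$. Let $d_n$ be the supremum of $|x_t-x_s|$ over all trajectories of (\ref{odee}) and all dyadic $[s,t]$ of level $n$, and put $\de=2^{-n}$. The flow is periodic and preserves order. So, at the cost of adding $\de$, it suffices to consider trajectories started at time $s$ from a point $y\in\de\mathbb Z\cap[0,1]$. For such a trajectory, subtracting (\ref{spde}) at $y$ from (\ref{labe}) on $[s,t]$ gives
\begin{equation}\label{loc}
\begin{split}
U^\ep_t(x_t)-U^\ep_t(y)={}&-J^\ep_{s,t}(y)+\int_s^t\big[N^\ep(dv,x_v)-N^\ep(dv,y)\big]\\
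&+\Big[\int_s^tK^\ep(dv,x_v)-K^\ep_{s,t}(y)\Big].
\end{split}
\end{equation}

Suppose that $d_k\le2^{-2k/3}$ for all $k>n$. The proof of (\ref{sew}) then bounds the last bracket by $C\|K^\ep\|_*\de^{1+\theta}$. Also $|x_v-y|\le C_0\de^{2/3}$ on $[s,t]$, with an absolute constant $C_0$. So on this event the stochastic integral in (\ref{loc}) equals the integral $\tilde N$ obtained by inserting the factor $1_{\{|x_v-y|\le C_0\de^{2/3}\}}$. By BDG, $\|\tilde N\|_q\le C\de^{5/6}$.

Let $\Xi$ be $1+\|K^\ep\|_*$ plus the supremum of $\de^{-\alpha}(|J^\ep_{s,t}(y)|+|\tilde N|)$ over all $n$, $[s,t]$ and $y$ as above. There are at most $C4^n$ terms of level $n$, so by Proposition \ref{defect} the variable $\Xi$ is bounded in every $L^q$. Since $\rho^\ep$ is bounded below, we have shown that
\[d_k\le2^{-2k/3}\text{ for all }k>n\quad\Longrightarrow\quad d_n\le C_1\Xi2^{-n\alpha}.\]
The premise holds for large $n$, because the velocity in (\ref{odee}) is bounded. Let $n_0$ be the least $n\ge0$ with $C_1\Xi2^{-n\alpha}\le2^{-2n/3}$. Downward induction gives $d_n\le C_1\Xi2^{-n\alpha}$ for all $n\ge n_0$. Chaining then yields $H_\ep\le C\Xi2^{n_0}$, and $2^{n_0}$ is bounded by a constant times a power of $\Xi$.
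\end{proof}

The next lemma extends the Yamada-Watanabe argument to a drift that need not have bounded variation.

\begin{lemma}\label{yw}
Let $L\ge1$, $a\ge0$, and let $\tau\le T$ be a stopping time. Let $z$ and $D=D_0+m+R$ be continuous adapted processes, with $z_0$ deterministic and $m_0=R_0=0$. Let $m$ be a local martingale with $d\la m\ra_t=\gamma_tdt$. Suppose that for $0\le s\le t\le\tau$,
\begin{enumerate}
\item[(i)] $|z_t-z_s|\le L(t-s)^{2/3}$;
\item[(ii)] $L^{-1}|z_t|-a\le|D_t|\le L|z_t|+a$;
\item[(iii)] $L^{-1}|z_t|\le\gamma_t\le L|z_t|$ for almost every $t$ with $|z_t|\le1$;
\item[(iv)] $|R_t-R_s|\le L\big((t-s)^{1+\theta}+|z_s|(t-s)^{1/3+\theta}\big)$.
\end{enumerate}
Then there are $r_0>0$ and $C$, depending only on $L$ and $T$, such that for $0<r\le r_0$ and $a\le a_0(r,L,T)$,
\begin{equation}\label{exit}
\PP\Big(\sup_{t\le\tau}|z_t|\ge r\Big)\le\frac Cr\Big(|z_0|+\frac1{|\log a|}\Big).
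\end{equation}
If $a=0$, the last term is absent, and for $0<t\le T$,
\begin{equation}\label{surv}
\PP\big(t\le\tau,\ z_s\ne0\text{ for all }s\le t\big)\le C|z_0|/t.
\end{equation}
\end{lemma}

\begin{proof}
The hypotheses for $a=0$ imply those for every $a>0$. So let $0<4La\le r\le1/2$ and $|z_0|<r$. We work up to the time $\tau_r=\tau\wedge\inf\{t:|z_t|\ge r\}$.

We first replace $R$ by an absolutely continuous process. Put
\[b_t=|z_t|+4La,\qquad T_0=0,\qquad T_{k+1}=T_k+(b_{T_k}/2L)^{3/2}.\]
By (i) and (iv), for $t\in[T_k,T_{k+1}]$,
\[|b_t-b_{T_k}|\le b_{T_k}/2,\qquad|R_t-R_{T_k}|\le Cb_{T_k}^{3(1+\theta)/2}.\]
Let $\tilde R=0$ on $[0,T_1]$. For $k\ge1$, let $\tilde R$ run linearly from $R_{T_{k-1}}$ to $R_{T_k}$ on $[T_k,T_{k+1}]$. This process is adapted, its derivative $\mu$ satisfies $|\mu|\le Cb^\theta$, and $|R-\tilde R|\le Cb^{3/2}$. Choose $r_0$ so small that the last bound is at most $b/4L$. Then the semimartingale $Y=D_0+m+\tilde R$ satisfies
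\begin{equation}\label{Y}
\tfrac3{4L}|z|-2a\le|Y|\le2L|z|+2a.
\end{equation}
Consequently there are constants $c,\Lambda>0$ such that
\begin{equation}\label{Yc}
c|Y|\le\gamma\le C|Y|,\qquad|\mu|\le\tfrac12\Lambda|Y|^{\theta-1}\gamma\qquad\text{when }|Y|\ge4a.
\end{equation}

Let $w(y)=\exp(-\Lambda y^\theta/\theta)$ and
\[\psi(y)=\min\Big\{1,\frac{2\log^+(y/4a)}{|\log a|}\Big\},\qquad\Psi(y)=\int_0^{|y|}w(u)\psi(u)du.\]
The function $\Psi'$ is Lipschitz and vanishes on $[-4a,4a]$. By (\ref{Yc}),
\[\mu\Psi'(Y)+\tfrac12\gamma\Psi''(Y)\le\tfrac12\gamma\psi'(|Y|)\le C/|\log a|.\]
It\^o's formula gives $\EE\Psi(Y_{\tau_r})\le L|z_0|+a+C/|\log a|$. Since $\psi=1$ on $[4\sqrt a,\infty)$, (\ref{Y}) shows for small $a$ that $\Psi(Y_{\tau_r})\ge r/C$ when $|z_{\tau_r}|=r$. This proves (\ref{exit}).

For (\ref{surv}), take $r=r_0$, and let $\tau'$ be the minimum of $\tau_r$ and the first time that $|Y|\le4a$. By (\ref{Yc}), $\Theta=\int_0^{|Y|}w(u)du$ is a supermartingale up to $\tau'$, and $d\la\Theta\ra_s\ge c'\Theta_sds$. For $t'>t$ put
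\[G(s,y)=1-\exp\Big(-\frac{2y}{c'(t'-s)}\Big).\]
This function is increasing and concave in $y$, and $\partial_sG+\frac12c'y\partial_y^2G=0$. So $G(s,\Theta_s)$ is a supermartingale up to $t\wedge\tau'$. Letting $t'\downarrow t$ gives $\PP(\tau'\ge t)\le C(|z_0|+a)/t$. By (\ref{Y}), $\tau'\ge t$ whenever $\tau_r\ge t$ and $\min_{s\le t}|z_s|>8La$. Let $a\to0$, and add the probability (\ref{exit}) of reaching $r_0$.
\end{proof}

\begin{theorem}\label{main}
For each $y\in\RR$, equation (\ref{ode}) has a solution $X(y)$ starting from $y$, and any two such solutions are indistinguishable. The solution is adapted to the filtration generated by $\ze_0$ and $W$. For every mollifier $\kappa$, every $T$ and every $\alpha<3/4$,
\[X^\ep(y)\to X(y)\quad\text{in probability in }C^\alpha[0,T]\quad\text{as }\ep\to0.\]
In particular, this holds for (\ref{slider}) for all $\beta\in\RR$ and $\lambda\ne0$.
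\end{theorem}

\begin{proof}
For an adapted path $x$ with $[x]<\infty$, let $e_t(x)$ be the left side of (\ref{lab}) minus the right side. We claim that $\sup_{t\le T}|e_t(X^\ep)|\to0$ in probability. Compare (\ref{lab}) with (\ref{labe}) term by term, noting that $[X^\ep]$ is tight by Lemma \ref{apriori}. The terms with $U$ and $J$ are handled by Proposition \ref{defect}. For the term with $K$, apply (\ref{Rb}) with $F=K^\ep-K$ and $x'=0$. For the It\^o integrals, observe that $\check\kappa_\ep*(\chi_x\rho^\ep_v)\to\chi_x\rho_v$ in $L^2(\TT)$, uniformly over $v\le T$ and bounded $x$. The claim follows.

Now let $x$ and $x'$ be two adapted $2/3$-H\"older paths with deterministic starting points. Put $z=x-x'$ and
\[D_t=U_t(x_t)-U_t(x'_t)-e_t(x)+e_t(x').\]
Then $D=D_0+m+R$, where $R$ is as in Lemma \ref{young} with $F=K$, and
\[d\la m\ra_t=\Big|\int_{x'_t}^{x_t}\rho_t(u)^2\si_t(u)^2du\Big|\,dt\qquad\text{when }|z_t|\le1.\]
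Let $\tau$ be the minimum of $T$, $S$, the first time that $|e(x)|+|e(x')|$ exceeds $a$, and the first time $t$ that $\|K\|_*+[x]+[x']$, computed over $[0,t]$, exceeds a number $L_0$. Then Lemma \ref{yw} applies, with a constant $L$ that depends on $L_0$ but not on $a$.

If $x$ and $x'$ are solutions starting from $y$, take $a=0$. By (\ref{exit}) they agree up to $\tau$. Letting $L_0\to\infty$ proves uniqueness.

Next take $x=X^\ep(y)$ and $x'=X^{\ep'}(y)$. For small $r$ and then small $a$,
\[\PP\Big(\sup_{t\le T}|z_t|\ge r,\ S>T\Big)\le\PP(\tau<T<S)+\frac{C(L_0)}{r|\log a|}.\]
Let $\ep,\ep'\to0$, then $a\to0$, and then $L_0\to\infty$. This shows that $X^\ep(y)$ is Cauchy in probability for the uniform norm. By Lemma \ref{apriori} and interpolation, it converges in every $C^\alpha$, $\alpha<3/4$. Its limit $X(y)$ has the asserted adaptedness.

It remains to pass to the limit in $e(X^\ep)$. The term with $U$ and the It\^o integral are continuous under uniform convergence in probability. For the last term, (\ref{Rb}) on a partition of mesh $\de$ gives
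\[\sup_t|R_t|\le C\|K\|_*(1+[x]+[x'])\Big(\de^\theta+\de^{-2/3}\sup_t|z_t|\Big),\]
with $\de$ arbitrarily small. Hence $e(X(y))=0$.
\end{proof}

\section{The coalescence and the local behavior}

Each mollified flow consists of diffeomorphisms. In this section we first show that the limit is very far from injective.

\begin{theorem}\label{coal}
If $y\le y'$, then a.s.\ $X_t(y)\le X_t(y')$ for all $t$, and the two trajectories coincide after their first meeting. Almost surely, for every $t>0$, the set $\{X_t(y)\bmod1:\ y\in\mathbb Q\}$ is finite.
\end{theorem}

\begin{proof}
The order and the identity $X(y+1)=X(y)+1$ are inherited from $X^\ep$. Applying (\ref{exit}) with $a=z_0=0$, from the first meeting time onward, shows that two trajectories stay together.

By Lemma \ref{apriori} and Fatou's lemma, $\sup_{y\in\mathbb Q}[X(y)]$ is a.s.\ finite. Let $\tau$ be the minimum of $T$, $S$, and the first time $t$ that $\|K\|_*+\sup_{y\in\mathbb Q}[X(y)]$, computed over $[0,t]$, exceeds $L_0$. Lemma \ref{yw} applies to all rational pairs with this one stopping time. For rationals $0=y_0<\dots<y_n=1$, (\ref{surv}) gives
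\[\EE\Big[1_{\{t\le\tau\}}\#\{j:X_t(y_j)\ne X_t(y_{j-1})\}\Big]\le\frac Ct\sum_j(y_j-y_{j-1})=\frac Ct.\]
Let the partition exhaust the rationals in $[0,1]$, and then let $L_0\to\infty$. This proves finiteness at each fixed $t$. The number of points cannot increase with time, so the conclusion holds for all $t>0$ simultaneously.
\end{proof}

By monotonicity, a passive density that is initially uniform is therefore concentrated on finitely many atoms at every positive time. We finally describe a single trajectory.

\begin{theorem}\label{fbm}
Fix $t>0$ and $y\in\RR$, and write $X=X(y)$. As $\de\to0$, in the sense of finite-dimensional distributions,
\[\big(\de^{-3/4}(X_{t+\de u}-X_t)\big)_{u\ge0}\Longrightarrow\Big(\frac2{3\sqrt{2\pi}}\Big)^{1/2}\si_t(X_t)\,(B_u)_{u\ge0},\]
where $B$ is a standard fractional Brownian motion of index $3/4$, independent of $\si_t(X_t)$.
\end{theorem}

\begin{proof}
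Fix $u>0$ and put $t'=t+\de u$, $\eta=\de^{9/10}$, $s=t-\eta$ and $r=\de^{3/5}$. Identity (\ref{loc}) holds without superscripts on $[t,t']$, with $X_t$ in place of $y$. Its martingale is of order $\de^{5/6}$ in probability, and its last term is of order $\de^{1+\theta}$ by (\ref{Rb}). Thus
\begin{equation}\label{exp}
\big(\rho_t(X_t)+o_\PP(1)\big)(X_{t'}-X_t)=-J_{t,t'}(X_t)+o_\PP(\de^{3/4}).
\end{equation}

Let $\psi$ be an even mollifier at scale $r$, supported in $[-r,r]$. Define
\[Z_v(x)=\int_s^v\!\!\int_\TT p_{v-w}(x-a)W(dw\,da),\qquad G_u(x)=\frac12\int_t^{t'}(\psi'*Z_v)(x)dv.\]
For $v\in[t,t']$ and $|x'-x|\le r$ we claim that
\begin{equation}\label{lin}
\big\|\rho_v(x')-\rho_v(x)-\rho_s(x)\si_s(x)(Z_v(x')-Z_v(x))\big\|_q\le C\big(r\eta^{-1/4}+r^{1/2}\eta^{1/4}\big).
\end{equation}
Indeed, restart (\ref{she}) at time $s$. By (\ref{hol}), the increment of $P_{v-s}\ze_s$ has $L^q$ norm at most $Cr\eta^{-1/4}$. Freezing $g(\ze)$ at $g(\ze_s(x))$ costs $Cr^{1/2}\eta^{1/4}$, by BDG, (\ref{hol}) and the heat kernel bound
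\[\int_0^{2\eta}\!\!\int_{|a-x|\le1/2}|p_w(x'-a)-p_w(x-a)|^2(\sqrt\eta+|a-x|)\,da\,dw\le Cr\sqrt\eta.\]
Freezing the derivative of $e^\ell$ at $\ze_s(x)$ has the same cost. This proves (\ref{lin}).

Integrating (\ref{lin}) against $\psi'$ and over $[t,t']$ multiplies its right side by $C\de/r$, which gives $C\de^{31/40}$. By (\ref{Jb}) and Kolmogorov's criterion, the oscillation of $J_{t,t'}$ on $[x-2r,x+2r]$ has $L^q$ norm at most $C\sqrt{\de r}=C\de^{4/5}$. Hence
\[\Big\|\sup_{|x'-x|\le2r}|J_{t,t'}(x')-\rho_s(x)\si_s(x)G_u(x)|\Big\|_q\le C\de^{31/40}.\]
Since $q$ is arbitrary, this error is $o_\PP(\de^{3/4})$ uniformly over $x\in r\mathbb Z\cap[0,1]$. Let $\bar x$ be the point of this grid nearest to $X_s$ modulo $1$. The path $X$ is $0.7$-H\"older continuous, so $|X_t-X_s|\le r$ with probability tending to one. Then (\ref{exp}) becomes
\[X_{t'}-X_t=-\big(\si_s(\bar x)+o_\PP(1)\big)G_u(\bar x)+o_\PP(\de^{3/4}).\]

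The field $G$ is centered Gaussian, stationary in $x$ and independent of $\cF_s$. So the process $u\mapsto G_u(\bar x)$ is Gaussian and independent of $\si_s(\bar x)$. Also $\si_s(\bar x)\to\si_t(X_t)$ in probability. A Fourier expansion gives
\[\EE\big[(\psi'*Z_v)(x)(\psi'*Z_{v'})(x)\big]=\big(\psi*\psi*(p_{|v-v'|}-p_{v+v'-2s})\big)(0).\]
Since $r^2/\de\to0$ and $\de/\eta\to0$, dominated convergence yields
\[\de^{-3/2}\EE[G_uG_{u'}]\to\frac14\int_0^u\!\!\int_0^{u'}\frac{da\,da'}{\sqrt{2\pi|a-a'|}}=\frac{u^{3/2}+u'^{3/2}-|u-u'|^{3/2}}{3\sqrt{2\pi}}.\]
This is the required covariance.
\end{proof}

\begin{remark}
Our results concern the circle and bounded time intervals. They do not address the large time exponents discussed in \cite{BP,DK}. We expect that the diffusions of \cite{DD} also converge to $X$ as their diffusivity tends to zero. This is not proved here, since Lemma \ref{young} does not apply to paths of Brownian regularity.
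\end{remark}

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{shear}} Put $\eta=t-s$ and $F(x)=\EE_s\rho^\ep_t(x)$. For $c\in\RR$, let $\ze^c$ solve, for $u\in[s,t]$,
\[\ze^c_u(x)=P_{u-s}\ze_s(x+c(u-s))+\int_s^u\!\!\int_\TT p_{u-v}(x-y+c(u-v))g(\ze^c_v(y))W(dv\,dy).\]
The field $\ze_u(x+c(u-s))$ solves the same equation with $W$ replaced by its image under the shear $(v,y)\mapsto(v,y-c(v-s))$. That image is again a white noise independent of $\cF_s$. Therefore
\begin{equation}\label{gal}
F(x+c\eta)=\EE_s\exp\big((\kappa_\ep*\ell(\ze^c_t))(x)\big).
\end{equation}

Let $\ze^{c,n}$ be the Picard iterates for $\ze^c$, starting from zero. They are smooth in $c$ as $L^q$-valued functions. We claim that, uniformly in $n,c,u$ and $x$,
\begin{equation}\label{pic}
\|\partial_c^j\ze^{c,n}_u(x)\|_q\le C\eta^{1/4+j/2},\qquad j=1,2,3.
\end{equation}
The $j$th derivative of the first term in the equation is $(u-s)^j\partial_x^jP_{u-s}\ze_s$, evaluated at a shifted point. It obeys this bound by (\ref{hol}), because $\int_\TT\partial_x^jp_{u-s}=0$. For the kernel we have
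\[\int_\TT|\partial_c^i\,p_v(y+cv)|^2dy\le Cv^{i-1/2},\qquad i\ge0.\]

We use induction on $j$, for all $q$ at once. Differentiate the stochastic integral $j$ times, and set aside the term containing $g'(\ze^{c,n})\partial_c^j\ze^{c,n}$. In every other term, $i$ derivatives fall on the kernel, and the remaining factor has $L^q$ norm at most $C\eta^{(j-i)/2}$ by the induction hypothesis. By BDG, such a term contributes at most $C\eta^{1/4+j/2}$. So $A_n(u)=\sup_{c,x}\|\partial_c^j\ze^{c,n}_u(x)\|_q^2$ satisfies
\[A_{n+1}(u)\le C\eta^{1/2+j}+C\int_s^u(u-v)^{-1/2}A_n(v)dv.\]
Iterating this inequality proves (\ref{pic}).

Now replace $\ze^c$ by $\ze^{c,n}$ on the right side of (\ref{gal}). By the chain rule and (\ref{pic}), its $j$th derivative in $c$ has $L^q$ norm at most $C\eta^{1/4+j/2}$, uniformly in $n$ and $\ep$. Letting $n\to\infty$, the $j$th difference quotients of $c\mapsto F(x+c\eta)$ obey the same bound. Since $F$ is smooth for $\ep>0$, we conclude that $\eta^j\|\partial_x^jF(x)\|_q\le C\eta^{1/4+j/2}$. \qed

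\end{document}
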